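\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}

\title{A strong local-global principle for Bessel models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $Sp_{2n}$ over a number field, with $n\geq 3$. If $n$ is even, assume that almost all local components of $\pi$ are generic. Let $T$ be a nondegenerate symmetric matrix, of any signature, for which every local component has a Bessel model. We prove that the $T$-th Fourier coefficient of $\pi$ is faithful: at any finite set of places, the functionals that it defines span a dense subspace of the space of all local Bessel functionals.

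As applications we obtain a Hasse principle for Fourier coefficients and the existence of nonzero Bessel periods with prescribed local components. At a real place where $T$ is definite, every Bessel functional of a given $O(T)$-type is a finite linear combination of global periods.
\end{abstract}

\maketitle

\section*{Introduction}

A cuspidal newform on the upper half plane has a nonzero first Fourier coefficient. In the language of representation theory, a single global coefficient realizes the Whittaker models of all the local components, and the theory of $L$-functions for $GL_n$ starts from this fact. On a symplectic group many cusp forms, including the holomorphic ones in degree at least two, have no Whittaker coefficient. One works instead with the coefficients along the Siegel parabolic subgroup, whose local counterparts are the generalized Bessel models.

Gomez and Wallach \cite{GW} computed the Bessel models of real induced representations when the stabilizer is compact, and Gomez \cite{Go} related them to the spectral decomposition of $L^2(N\backslash G;\chi)$. These models are far from unique. The integrals that motivate their study, such as those in \cite{NPS,PSR}, unfold to one particular global coefficient. It is therefore necessary to know which local models are realized by automorphic forms. We will show that, under a hypothesis in even degree, the global coefficient detects all of them.

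We need some notation. Let $F$ be a number field with adele ring $\A$, and fix a nontrivial character $\psi$ of $F\backslash\A$. We write $[H]=H(F)\backslash H(\A)$. Let $G=Sp_{2n}$, and let $P=MN$ be the Siegel parabolic subgroup, with elements
\[
m(a)=\begin{bmatrix}a&\\&{}^ta^{-1}\end{bmatrix},\qquad n(X)=\begin{bmatrix}1&X\\&1\end{bmatrix}.
\]
Given $B\in\Sym_n(F)$, set $B[a]={}^taBa$, $\chi_B(n(X))=\psi(\tr BX)$ and
\[
\phi_B(g)=\int_{[N]}\phi(ug)\chi_B(u)^{-1}\,du .
\]
If $T$ is nondegenerate, the stabilizer $M_T$ of $\chi_T$ in $M$ is the orthogonal group $O(T)$. Representations are always taken on their smooth vectors. If $\Sigma$ is a finite set of places, we factor an automorphic representation as $\pi=\pi_\Sigma\otimes\pi^\Sigma$ and set
\[
Wh_T(\pi_\Sigma)=\{\lambda\in\pi_\Sigma'\ |\ \lambda(\pi(u)\xi)=\chi_T(u)\lambda(\xi)\text{ for all }u\in N(F_\Sigma)\},
\]
where the prime denotes the continuous dual.

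\begin{thm}\label{main}
Let $n\geq3$, and let $\pi$ be an irreducible cuspidal automorphic representation of $G(\A)$. If $n$ is even, assume that $\pi_v$ is generic for almost all $v$. Let $T$ be a nondegenerate matrix such that $Wh_T(\pi_v)\neq0$ for every $v$. Let $\Sigma$ be a finite set of places and let $\xi\in\pi_\Sigma$. If $\lambda(\xi)\ne0$ for some $\lambda\in Wh_T(\pi_\Sigma)$, then there are $\xi'\in\pi^\Sigma$ and $h\in M_T(\A)$ such that
\[
(\xi\otimes\xi')_T(h)\neq0 .
\]
\end{thm}

Equivalently, the functionals $\xi\mapsto(\xi\otimes\xi')_T(h)$ span a dense subspace of $Wh_T(\pi_\Sigma)$, for the topology of pointwise convergence. Observe that the hypothesis for even $n$ holds whenever $\pi$ is tempered. The weakest case of the theorem, with $\Sigma$ empty, is a Hasse principle.

\begin{cor}\label{hasse}
Let $\pi$ be as in Theorem \ref{main}, and let $T$ be nondegenerate. Then $\pi$ has a nonzero $T$-th Fourier coefficient if and only if $Wh_T(\pi_v)\neq0$ for every $v$.
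\end{cor}

The full statement gives information about periods. For a representation $\tau$ of $M_T(F_\Sigma)$, let $Wh_{T,\tau}(\pi_\Sigma)$ be the space of continuous $M_T(F_\Sigma)N(F_\Sigma)$-maps $\pi_\Sigma\to\tau\otimes\chi_T$. These are the spaces considered in \cite{Go}. Suppose that $\tau\otimes\tau'$ is an irreducible subrepresentation of $L^2([M_T])$, and fix $\xi'\in\pi^\Sigma$ and $\zeta'\in\tau'$. The formula
\[
\langle\Lambda(\xi),\zeta\rangle=\int_{[M_T]}(\xi\otimes\xi')_T(h)\,\overline{(\zeta\otimes\zeta')(h)}\,dh
\]
defines an element $\Lambda\in Wh_{T,\tau}(\pi_\Sigma)$, which we call a \emph{Bessel period}.

\begin{cor}\label{periods}
Let $\pi$ and $T$ be as in Theorem \ref{main}, with $T$ anisotropic over $F$. Let $\tau$ be an irreducible representation of $M_T(F_\Sigma)$ with compactly supported matrix coefficients. Then the Bessel periods span a dense subspace of $Wh_{T,\tau}(\pi_\Sigma)$. If $\Sigma$ consists of real places at which $T$ is definite, they span the whole space.
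\end{cor}

Howe \cite{Ho} and Li \cite{Li} proved that a cusp form has nonzero nondegenerate coefficients, and their method allows one to approximate $T$ at finitely many places. To reach a given rational class one has to control all the places at once. For holomorphic forms, Saha \cite{Sa}, B\"ocherer and Das \cite{BD}, and Anamby and Das \cite{AD} found nonzero coefficients of fundamental discriminant and, in odd degree, of prime discriminant. These results produce infinitely many classes rather than a prescribed one. Their use of Fourier--Jacobi coefficients, and of the primes represented by a quadratic form, is the model for Section \ref{odd}. Jiang and Zhang \cite{JZ} obtained nonzero Bessel periods for unitary groups in at most four variables.

For forms of half-integral weight, Waldspurger \cite{Wa} found that a central $L$-value obstructs the Hasse principle. The same $L$-value controls the coefficients of Ikeda's lifts \cite{Ik2}, so one cannot expect Theorem \ref{main} to hold for every $\pi$ of even degree. We do not determine the exact set of exceptions.

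The proof goes as follows. In Sections \ref{prelim} and \ref{jacobi} we develop tools that use translations only by the parabolic subgroup. This restriction is what gives faithfulness, and not only nonvanishing. In Section \ref{odd} we reduce the problem to degree two, and we settle the odd case by means of integral weight forms on $SL_2$. In the even case that step would lead to half-integral weight. In Section \ref{theta} we avoid this with a theta lift from $Sp_4$ to $O(6)$, where the weights are integral again. The comparison of two lifts that agree at finitely many places is modelled on Waldspurger's comparison of two Fourier coefficients. In Section \ref{even} we use a supercuspidal projection at an auxiliary place to ensure that the lift is not zero. The even case uses Arthur's classification for $Sp_4$ \cite{Ar}, whose proof has been completed in \cite{AGI,HD}.

\section{Fourier coefficients along abelian unipotent radicals}\label{prelim}

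We may assume that $T=\langle t_1,\dots,t_n\rangle$ is diagonal. Let $S$ be a finite set of places containing the archimedean ones. Let $\O$ be the ring of $S$-integers, and set $\hat\O=\prod_{\p\notin S}\O_\p$. A \emph{prime} will mean a prime of $\O$. We say that $S$ is \emph{adapted} if
\begin{enumerate}
\item $2,t_1,\dots,t_n$ are units of $\O$, and $\psi$ is unramified outside $S$;
\item every nonzero ideal of $\O$ has a totally positive generator;
\item $S$ contains a finite place $v_1$ at which $-1,t_1,\dots,t_n$ are squares.
\end{enumerate}
Every sufficiently large set is adapted, and from now on $S$ is adapted. We write $B\sim_ST$ if $B$ and $T$ are equivalent over $F_v$ for all $v\in S$. For scalars this means that $B/T$ is a square in $F_S$.

A \emph{bounded form} on a group $H$ is a smooth function on $[H]$, invariant under a compact open subgroup of the finite adelic points, all of whose right derivatives are bounded. Smooth cusp forms are examples. A form is \emph{spherical} if it is right invariant under $H(\hat\O)$.

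Let $(H,Q)$ be either a symplectic group with its Siegel parabolic subgroup, or the orthogonal group of an isotropic space of dimension at least three with the stabilizer of an isotropic line. Then $Q=LU$ with $U$ abelian. We say that a character $\chi$ of $[U]$ \emph{occurs} in $\phi$ if the coefficient $\phi_\chi$ is not identically zero \emph{on $Q(\A)$}. This depends only on the $L(F)$-orbit of $\chi$, and it is not affected by translating $\phi$ by $Q(\A)$. If $\phi$ is spherical and $\chi$ does not occur, then $\phi_\chi$ vanishes on $Q(F_S)H(\A^S)$, by the Iwasawa decomposition.

\begin{lemma}\label{dense}
A nonzero continuous function on $[H]$ is not identically zero on $Q(\A)$.
\end{lemma}

\begin{proof}
The variety $H/Q$ is smooth, projective and rational. By weak approximation, $H(F)Q(\A)$ is dense in $H(\A)$.
\end{proof}

We will also use the following form of the theorem of Eichler and Kneser.

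\begin{lemma}\label{EK}
Let $D$ be a quadratic space of dimension at least three which is isotropic at some place of $S$. Let $C=\prod_{\p\notin S}C_\p$ be a compact open subgroup of $SO(D)(\A^S)$ such that every unit of $\O_\p$ is a spinor norm from $C_\p$. Then
\[
SO(D)(\A)=SO(D)(F)\,SO(D)(F_S)\,C .
\]
\end{lemma}

\begin{proof}
By condition (2), the spinor norm of an adelic rotation is the product of a totally positive element of $F$, an element of $F_S^\times$ and a unit idele. These are spinor norms from the three factors \cite[101:8]{OM}. Rotations of spinor norm one are covered by strong approximation \cite[104:4]{OM}.
\end{proof}

The hypothesis on $C_\p$ holds if $C_\p$ contains the rotations of a unimodular lattice of rank two. Observe that
\begin{equation}\label{class}
Q(\A)=Q(F)Q(F_S)Q(\hat\O).
\end{equation}
For the Siegel parabolic subgroup this holds because $\O$ is principal. For the six-dimensional space in Section \ref{theta} it follows from Lemma \ref{EK}. Hence, if $\chi$ occurs in a spherical form $\phi$, there is an integral character in the $L(F)$-orbit of $\chi$ whose coefficient is nonzero on $Q(F_S)$.

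The next construction spreads a vector over the nearby characters.

\begin{lemma}\label{spread}
Let $R$ be a finite set of places, and let $\chi$ be a unitary character of $U(F_R)$ with open $L(F_R)$-orbit. To each vector $e$ in a smooth representation of $Q(F_R)$ of moderate growth one can attach a vector $e^\natural$, compatibly with continuous intertwining maps, as follows. Let $\lambda$ be a continuous functional that transforms by a unitary character $\chi'$ of $U(F_R)$. If $\chi'=\chi$, then $\lambda(e^\natural)=\lambda(e)$. In general, either $\lambda(e^\natural)=0$, or $\lambda(e^\natural)$ is a multiple of $\lambda(le)$ for some $l\in L(F_R)$ such that $\lambda\circ l$ transforms by $\chi$.
\end{lemma}

\begin{proof}
For $\chi'$ near $\chi$, choose $l(\chi')\in L(F_R)$ smoothly, with $l(\chi)=1$ and $\chi'(l(\chi')ul(\chi')^{-1})=\chi(u)$. Let $\delta$ be a test function on this neighborhood with $\delta(\chi)=1$, and set
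\[
e^\natural=\int_{U(F_R)}u\Big(\int\overline{\chi'(u)}\,\delta(\chi')\,l(\chi')e\,d\chi'\Big)du .
\]
The inner integral is rapidly decreasing in $u$. By Fourier inversion, $\lambda(e^\natural)=\delta(\chi')\lambda(l(\chi')e)$.
\end{proof}

Applying this to the Fourier coefficients of a bounded form $\phi$, we obtain two facts.
\begin{itemize}
\item[(a)] Every character that occurs in $\phi^\natural$ lies, over $F_R$, in the orbit of $\chi$.
\item[(b)] If $\chi$ comes from a character of $[U]$ that occurs in $\phi^\natural$, then $\phi_\chi(lg)\neq0$ for some $g\in H(\A^R)$ and some $l\in L(F_R)$ that fixes $\chi$.
\end{itemize}

\section{Jacobi forms}\label{jacobi}

Let $A\in\Sym_k(\O)$ be nondegenerate and let $r\geq1$. The Heisenberg group $U_A$ consists of triples $(\alpha,\beta,s)$, where $\alpha$ and $\beta$ are $k\times r$ matrices, $s$ is central, and the commutator of $\alpha$ and $\beta$ is $2\tr({}^t\alpha A\beta)$. Set $J=Sp_{2r}\ltimes U_A$. A \emph{Jacobi form of index $A$} is a bounded form on $J$ on which the center of $U_A$ acts by $\psi$.

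Let $P_J$ be the inverse image of the Siegel parabolic subgroup of $Sp_{2r}$. Let $N_J$ be the abelian group generated by the elements $\beta$, the elements $s$ and the Siegel unipotent radical. The characters of $N_J$ that extend $\psi$ are indexed by the symmetric matrices $B$ of size $k+r$ with upper left block $A$, and $P_J$ acts on them by changes of basis. We define $f_B$, and the occurrence of $B$ in $f$, as before. Lemma \ref{dense} and equation \eqref{class} hold for $(J,P_J)$ with the same proofs. For example, if $\phi$ is a bounded form on $Sp_{2(k+r)}$, its coefficient along $\Sym_k\subset N$ for the character $\chi_A$ gives a Jacobi form of index $A$. The Fourier coefficients of this Jacobi form are the $\phi_B$, and $P_J$ comes from a subgroup of $P$.

Assume that $k$ is even, so that the Weil representation $\omega$ of index $A$ is defined on $J(\A)$. It acts on the Schwartz functions $\varphi$ of the variable $\alpha$. Define
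\begin{equation}\label{FJ}
h_\varphi(g)=\int_{[U_A]}f(ug)\overline{\theta_\varphi(ug)}\,du,\qquad g\in Sp_{2r}(\A).
\end{equation}
This is a bounded form, because the $L^2$ norm of $u\mapsto\theta_\varphi(ug)$ is $\|\varphi\|$. Unfolding the theta series gives (see \cite{Ik1})
\begin{equation}\label{FJcoef}
(h_\varphi)_{B'}(g)=\int f_{A\oplus B'}(\alpha g)\,\overline{\omega(g)\varphi(\alpha)}\,d\alpha .
\end{equation}
In particular, if $B'$ occurs in $h_\varphi$, then $A\oplus B'$ occurs in $f$. Now suppose that $A$ is unimodular over $\O$ and $f$ is spherical, and take for $\varphi^S$ the characteristic function of the integral matrices. Then $h_\varphi$ is spherical. If $f_{A\oplus B'}(1)\neq0$, then $(h_\varphi)_{B'}(1)\neq0$ when $\varphi_S$ is close to a delta function.

The following lemma is in the spirit of Atkin--Lehner theory. It holds for any $k$.

\begin{lemma}\label{raise}
Let $r=1$, and let $f\neq0$ be a spherical Jacobi form of index $A$. There is an integral $B$ such that $f_B$ is nonzero on $P_J(F_S)$ and such that, for every prime $\p$ dividing $\det A$,
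\begin{enumerate}
\item the rank of $B$ modulo $\p$ is greater than that of $A$;
\item if $\p^2\nmid\det A$, then $B$ is invertible modulo $\p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $B$ good at $\p$ if it satisfies (1) and (2). This depends only on $B$ modulo $\p$. Hence, on vectors fixed by $N_J(\O_\p)$, a finite combination $E_\p$ of translations by $N_J(F_\p)$ projects onto the good characters. The operator $E_\p$ commutes with $P_J(\O_\p)$.

We claim that $E_\p$ is injective on the $J(\O_\p)$-fixed vectors of any smooth representation with central character $\psi$. Granting this, $\prod_\p E_\p f$ is not zero. It is invariant under $P_J(\hat\O)$, so it is nonzero on $P_J(F_S)$, by Lemma \ref{dense} and \eqref{class}. Its Fourier expansion provides $B$.

To prove the claim, write $A=A_0\oplus A_1$ over $\O_\p$, with $A_0$ unimodular and $A_1\equiv0$ modulo $\p$. By the Stone--von Neumann theorem \cite[Ch.~2]{MVW}, the representation is the tensor product of the Weil representation of index $A_0$ and a representation of index $A_1$, possibly of the metaplectic cover. A fixed vector has the form $\varphi^0\otimes e$, where $\varphi^0$ is the standard vector and $e$ is fixed by the integral points. The matrices in the spectrum of $\varphi^0\otimes e$ are those obtained by integral changes of basis from the matrices $A_0\oplus B_1$, with $B_1$ in the spectrum of $e$. We may therefore assume that $A\equiv0$ modulo $\p$.

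Suppose that $e\neq0$ is a fixed vector with $E_\p e=0$. If $\p^2\mid\det A$, all the matrices in the spectrum of $e$ vanish modulo $\p$. Then $e$ is fixed by $n(\p^{-1})$. This group and $SL_2(\O_\p)$ generate $SL_2(F_\p)$, so $e$ is fixed by all the conjugates of $U_A(\O_\p)$. These generate a group that contains the center, a contradiction.

If $\p^2\nmid\det A$, then $k=1$, and the off-diagonal entry of every matrix in the spectrum vanishes modulo $\p$. Thus $e$ is fixed by all $\beta\in\p^{-1}$. Conjugating by the Weyl element, it is also fixed by all $\alpha\in\p^{-1}$. But the commutators act by $\psi(2A\alpha\beta)$, which is not identically one.
\end{proof}

We will now treat degree one. This is the step that controls infinitely many places.

\begin{lemma}\label{SL2}
Let $h$ be a spherical bounded form on $SL_2$, and let $t\in\O^\times$. If some $b\sim_St$ occurs in $h$, then $t$ occurs in $h$.
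\end{lemma}

\begin{proof}
Let $h=\int h_x\,d\mu(x)$ be the spectral decomposition in $L^2$ with respect to the spherical Hecke algebra outside $S$. The fiber $\mathcal A_x$ at the eigenvalue $x$ is a representation of $SL_2(F_S)$, consisting of square integrable forms or of unitary Eisenstein series. Since $h$ is a smooth vector, its Fourier coefficients can be computed under the integral sign.

We claim that, for almost all $x$, the space $Wh_t(\mathcal A_x)$ is spanned by $h\mapsto h_t(1)$. In the continuous spectrum, $x$ determines the inducing character $\nu$ up to inversion. Thus $\mathcal A_x$ is one principal series, and $Wh_t(\mathcal A_x)$ is spanned by the Jacquet integral. The global coefficient is this integral divided by $L^S(1,\nu)$, and so it is nonzero for almost all $\nu$. For the constants, $Wh_t(\mathcal A_x)=0$.

In the cuspidal spectrum, $\mathcal A_x$ is a multiplicity free sum of members of one $L$-packet \cite[Theorems 4.1.1 and 4.1.2]{Ram}. Each local packet has exactly one member which is generic for $t$, and outside $S$ this is the spherical member. Hence $\dim Wh_t(\mathcal A_x)\leq1$. The member that is everywhere generic for $t$ is realized by restricting cusp forms from $GL_2$, and in this realization its $t$-th coefficient is not zero \cite{LL}. By multiplicity one there is no other realization. The spherical vectors have nonzero Whittaker functionals outside $S$, so the claim follows.

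Suppose that $t$ does not occur in $h$. Then $(\kappa h)_t$ vanishes on $P(F_S)$ for every Hecke operator $\kappa$. By the Stone--Weierstrass theorem, $(h_x)_t$ vanishes on $P(F_S)$ for almost all $x$. If $b\sim_St$ and $p\in P(F_S)$, the functional $h\mapsto h_b(p)$ is a $P(F_S)$-translate of an element of $Wh_t(\mathcal A_x)$. By the claim it vanishes on $h_x$. Thus $h_b$ vanishes on $P(F_S)$ for every $b\sim_St$, and by \eqref{class} no such $b$ occurs.
\end{proof}

\section{Reduction to degree two, and the case of odd degree}\label{odd}

Let $n\geq3$, and write $T=T_0\oplus T'$ with $T'=\langle t_{n-1},t_n\rangle$. A bounded form $\phi$ on $G$ is \emph{pure} if every matrix $B$ that occurs in it satisfies $B\sim_ST$. An integral matrix is \emph{primitive} if it is nonzero modulo every prime.

\begin{proposition}\label{reduce}
Let $\phi\neq0$ be spherical and pure. There is a primitive $B'\in\Sym_2(\O)$, with $B'\sim_ST'$, such that $\phi_{T_0\oplus B'}$ is nonzero on $P(F_S)$.
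\end{proposition}

\begin{proof}
Let $\mathcal B$ be the set of $B\in\Sym_n(\O)$ such that $\phi_B$ is nonzero on $P(F_S)$. It is nonempty by Lemma \ref{dense} and \eqref{class}, and it is stable under $GL_n(\O)$. Let $c_\p(B)$ be the corank of $B$ modulo $\p$. Choose $B\in\mathcal B$ such that $c=\max_\p c_\p(B)$ is as small as possible. We will show that $c\leq1$.

Let $A$ be the upper left block of $B$ of size $n-1$. After a change of basis, we may assume that $A$ is nondegenerate and that, at each prime dividing $\det B$, the corresponding hyperplane does not contain the radical of $B$ modulo $\p$. Then $c_\p(A)=c_\p(B)-1$ at these primes, and $c_\p(A)\leq1$ at the others. Apply Lemma \ref{raise} to the Jacobi form of index $A$ obtained from a suitable $P(F_S)$-translate of $\phi$. We get $B^+\in\mathcal B$ with $c_\p(B^+)\leq c_\p(A)$ if $\p\mid\det A$, and $c_\p(B^+)\leq1$ otherwise. Hence $c\leq\max(c-1,1)$, that is, $c\leq1$.

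At every prime, $B$ now has a unimodular summand of rank at least two, so it represents $t_1$ over $\O_\p$. It represents $t_1$ over $F_S$ by purity, and hence over $F$. It is isotropic at $v_1$, so by Lemma \ref{EK} its genus consists of one class. Therefore $B$ represents $t_1$ over $\O$. Since $t_1$ is a unit, $B$ is equivalent over $\O$ to $\langle t_1\rangle\oplus B_1$. Here $B_1$ has corank at most one at every prime, and $B_1\sim_S\langle t_2,\dots,t_n\rangle$. We repeat this argument until the size is two.
\end{proof}

\begin{theorem}\label{oddthm}
Let $n\geq3$ be odd, and let $\phi\neq0$ be a spherical pure bounded form. Then $T$ occurs in $\phi$.
\end{theorem}

\begin{proof}
Take $B'$ as in Proposition \ref{reduce}. It represents a prime element $\varpi$ of $\O$. This is Weber's classical theorem, and we recall the reason. If $B'$ is anisotropic, it is the normalized norm form of an invertible ideal in a quadratic order, and every ring class contains prime ideals of degree one. If it is isotropic, it is equivalent to $x(ax+by)$ with $a$ and $b$ coprime, and Dirichlet's theorem applies.

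Set $\p=(\varpi)$ and $A=T_0\oplus\langle\varpi\rangle$. After a change of basis, $A$ is the upper left block of $T_0\oplus B'$. By Lemma \ref{raise}, there is $B\in\mathcal B$ with upper left block $A$ which is invertible modulo $\p$. Let $S'=S\cup\{\p\}$. Over the $S'$-integers, $B$ is equivalent to $A\oplus\langle b\rangle$ for some $b$.

The binary form $T'$ represents $\varpi$ at the places of $S$, because $B'$ does. It also represents $\varpi$ at the primes different from $\p$, because $T'$ is unimodular and $\varpi$ is a unit there. By Hilbert reciprocity it does so at $\p$, and hence over $F$. Thus $T$ is equivalent to $A\oplus\langle t\rangle$, where $t=\varpi t_{n-1}t_n$ is an $S'$-unit.

Comparing determinants, we see that $b\sim_St$. At $\p$, the complements of $T_0$ in $B$ and in $T$ are unimodular binary forms that represent $\varpi$. Both are therefore hyperbolic, and so $b\sim_{S'}t$.

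Translate $\phi$ by $P(F_{S'})$ so that $\phi_{A\oplus\langle b\rangle}(1)\neq0$. The size $n-1$ of $A$ is even, so \eqref{FJ} gives a bounded form $h_\varphi$ on $SL_2$, spherical outside $S'$, in which $b$ occurs. By Lemma \ref{SL2}, $t$ occurs in $h_\varphi$. Hence $A\oplus\langle t\rangle$ occurs in $\phi$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{main} for odd $n$)]
Choose an adapted $S\supset\Sigma$ outside of which $\pi$ is unramified. For $v\in S\setminus\Sigma$, choose $\xi_v\in\pi_v$ on which some element of $Wh_T(\pi_v)$ is not zero. Let $\phi$ be the tensor product of $\xi$, the $\xi_v$, and a spherical vector $\xi^0$ outside $S$. Apply Lemma \ref{spread} with $R=S$ and $\chi=\chi_T$. The form $\phi^\natural$ is nonzero, spherical and pure. By Theorem \ref{oddthm}, $T$ occurs in $\phi^\natural$, and fact (b) gives the conclusion.
\end{proof}

\section{Theta lifting from $Sp_4$ to $O(6)$}\label{theta}

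In this section $G=Sp_4=Sp(W)$ and $T=\langle t_1,t_2\rangle$. We assume that $S$ contains a finite place $v_0$, of odd residual characteristic, at which $T$ is split.

We fix a generic supercuspidal representation $\rho$ of $Sp_4(F_{v_0})$ whose Langlands parameter is $\sigma_4\oplus\epsilon$. Here $\sigma_4$ is irreducible of dimension four, and $\epsilon$ is the unramified quadratic character. To obtain $\sigma_4$, induce from the unramified quartic extension a tame regular character that is trivial on the quadratic subextension. The packet of $\sigma_4\oplus\epsilon$ consists of supercuspidal representations, and it has a generic member for each Whittaker datum \cite{GT1}. The goal of this section is the following result.

\begin{proposition}\label{two}
Let $\Phi$ be a spherical bounded form on $Sp_4$ which generates a multiple of $\rho$ at $v_0$. If some $B\sim_ST$ occurs in $\Phi$, then $T$ occurs in $\Phi$.
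\end{proposition}

We first need two lemmas on the orthogonal side. Let $\HH$ be the hyperbolic plane, and let $V=T\oplus\HH^2$. Choose a basis $e_1,e_2,y_1,y_2,e_2^*,e_1^*$ with $(e_i,e_i^*)=1$ and $(y_i,y_i)=t_i$, all other products being zero. It spans a unimodular $\O$-lattice. Let $V_1$ and $\mathcal L$ be the span of $e_2,y_1,y_2,e_2^*$ over $F$ and over $\O$, respectively.

Let $P_i\subset O(V)$ be the stabilizer of $\langle e_1,\dots,e_i\rangle$, with unipotent radical $N_i$. We identify the Lie algebra with $\bigwedge^2V$. Each $z\in V_1$ defines a character $\exp(e_1\wedge u)\mapsto\psi((u,z))$ of $[N_1]$, and we write $f_z$ for the corresponding coefficient. If $(z,z)\neq0$, the orbit of this character under the Levi subgroup is determined by the square class of $(z,z)$.

\begin{lemma}\label{orth1}
Let $f\neq0$ be a spherical bounded form on $O(V)$. Assume that $(z,z)\sim_St_1$ for every $z$ that occurs in $f$. Then $y_1$ occurs in $f$.
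\end{lemma}

\begin{proof}
The set of $z\in\mathcal L$ such that $f_z$ is nonzero on $P_1(F_S)$ is nonempty and stable under $O(\mathcal L)$. Write such a vector as $z=de_2^*+y+ce_2$, with $y\in T$. Using $O(\mathcal L)$, we may assume that $d\neq0$.

The coefficient of $f$ along the center of $N_2$, for the character $\psi(d\,\cdot)$, is a Jacobi form on $SL(\langle e_1,e_2\rangle)\ltimes N_2$ of index $A=-dT/2$. Here $N_J$ comes from $N_1$, and $P_J$ comes from a subgroup of $P_1$. The coefficient $f_z$ corresponds to the matrix
\[
\begin{bmatrix}-dT/2&Ty/2\\ {}^t(Ty)/2&c\end{bmatrix},
\]
which is equivalent over $F$ to $A\oplus\langle(z,z)/2d\rangle$. By Lemma \ref{raise}, applied to a translate of $f$, we may assume that $(y,c)$ is nonzero modulo every prime dividing $d$. Then $z$ is primitive in $\mathcal L$.

Set $z'=e_2^*+\frac12(z,z)e_2$. By Witt's theorem, $z$ and $z'$ are conjugate under $SO(V_1)(F)$ and under $SO(\mathcal L_\p)$ for every $\p$. The orthogonal complement of $z'$ in $V_1$ is isotropic over $F_S$, since $(z,z)\sim_St_1$. The stabilizer of $\mathcal L_\p$ in its rotation group contains $SO(T)(\O_\p)$. By Lemma \ref{EK}, $z$ and $z'$ are conjugate under $SO(\mathcal L)$. We may therefore assume that $z=z'$.

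Now the index $A=-T/2$ is unimodular of even size. Formula \eqref{FJ}, applied to a translate of $f$, gives a spherical bounded form on $SL_2$ in which $(z,z)/2$ occurs. By Lemma \ref{SL2}, $t_1/2$ occurs in it. Hence $e_2^*+\frac12t_1e_2$ occurs in $f$, and this vector has the same norm as $y_1$.
\end{proof}

Let $N'=\exp(e_2\wedge Fy_2)$, with the character $\exp(e_2\wedge u)\mapsto\psi((u,y_2))$. Let $f^\flat$ be the coefficient of $f_{y_1}$ along $N'$, and let $\chi^\flat$ be the resulting character of $N_1N'$. Let $f_{y_1,y_2}$ be the coefficient of $f$ along $N_2$ for the character that is trivial on the center and sends $\exp(e_i\wedge u)$ to $\psi((u,y_i))$, for $u\in T$.

These two coefficients differ by an exchange of the root groups $U'=\exp(Fe_1\wedge e_2^*)$ and $U''=\exp(Fe_2\wedge y_1)$. Indeed, if $f^0$ is the coefficient along $(N_1\cap N_2)N'$ for the common character, then
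\[
f^0(g)=\sum_{\gamma\in U''(F)}f^\flat(\gamma g)=\sum_{\gamma\in U'(F)}f_{y_1,y_2}(\gamma g),
\]
while $f^\flat$ and $f_{y_1,y_2}$ are the integrals of $f^0$ over $[U']$ and $[U'']$. Both root groups lie in $P_2$. Hence
\begin{equation}\label{exchange}
f^\flat|_{P_2(\A)}=0\quad\Longleftrightarrow\quad f_{y_1,y_2}|_{P_2(\A)}=0 .
\end{equation}

\begin{lemma}\label{orth2}
Let $\mathcal F$ be a smooth representation of $O(V)(F_S)$ of moderate growth, embedded in the spherical bounded forms so that evaluation is continuous. Let $\lambda$ be a continuous functional on $\mathcal F$ that transforms by $\chi^\flat$ under $N_1N'(F_S)$. If $\lambda(f)\neq0$, then $f^\flat$ is nonzero on $P_2(\A)$.
\end{lemma}

\begin{proof}
Suppose not. Then $f^\flat$ vanishes on $P_2(F_S)O(V)(\A^S)$. Choose $u\in N'(F_S)$ with $\chi^\flat(u)\neq1$, and set $e=f-uf$. Then $\lambda(e)\neq0$.

The stabilizer of the character $y_1$ in the Levi subgroup of $P_1$ is $L_1=\{\pm1\}\times O(\langle e_2,y_2,e_2^*\rangle)$. Fix $g\in O(V)(\A^S)$, and consider the function $l\mapsto e_{y_1}(lg)$ on $[L_1]$. Restrict it to $(L_1\cap P_2)(\A)$ and expand it along $N'$. The constant term vanishes by the definition of $e$. The other terms are values of $e^\flat$ on $P_2(F_S)O(V)(\A^S)$, so they vanish too. By Lemma \ref{dense}, the function is zero on $L_1(\A)$.

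Now apply Lemma \ref{spread} to $e$, with $Q=P_1$, $R=S$ and the character $y_1$. We have $\lambda(e^\natural)=\lambda(e)\neq0$. By fact (a), $e^\natural$ satisfies the hypothesis of Lemma \ref{orth1}. By fact (b), $y_1$ does not occur in $e^\natural$. This is a contradiction.
\end{proof}

We realize the Weil representation of $G\times O(V)$ in the mixed model, on the Schwartz functions on $W^2\oplus T^2$. The group $G$ acts linearly on $W^2$, and it acts on the functions on $T^2$ by the Schr\"odinger model. We normalize the latter so that $N$ acts at a point of $T^2$ through its Gram matrix. Let $\theta(\varphi\otimes\Phi)$ be the integral over $[G]$ of the theta kernel against the conjugate of a cusp form $\Phi$. For a suitable basis $w=(w_1,w_2)$ of the Lagrangian fixed by $N$,
\begin{equation}\label{unfold}
\theta(\varphi\otimes\Phi)_{y_1,y_2}(h)=\int_{N(\A)\backslash G(\A)}\overline{\Phi_T(g)}\;\omega(g,h)\varphi(w;y_1,y_2)\,dg .
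\end{equation}
This is the usual unfolding, as in \cite{Ral}. Integration over the center of $N_2$ keeps the pairs in $W(F)^2$ that span an isotropic subspace. A pair of rank less than two does not contribute, because its term is invariant under a subgroup of $N_2$ on which the character is nontrivial. The remaining pairs form the orbit of $w$, whose stabilizer is $N$. On this orbit, integration over $[N_2]$ selects the point $(y_1,y_2)$ of $T^2$.

\begin{proof}[Proof (of Proposition \ref{two})]
The form $\Phi$ is cuspidal, because $\rho$ is supercuspidal. By weak approximation we may assume that $B=\langle b_1,b_2\rangle$, with $b_i\sim_St_i$. Let $V^*=B\oplus\HH^2$, and mark the objects attached to $V^*$ with a star. Identify $V^*$ with $V$ over $F_S$, in such a way that each $y_i^*$ is a multiple of $y_i$. The two Weil representations then have the same component $\mathcal S_S$ at $S$. After translating $\Phi$ by $P(F_S)$, we may assume that $\Phi_B(p^S)\neq0$ for some $p^S\in M(\A^S)$.

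\emph{Step 1. A choice of data.}
Let $\bar P$ be the parabolic subgroup opposite to $P$. By the theorem of Dixmier and Malliavin \cite{DM}, $\Phi$ is a finite sum
\[
\Phi(g)=\sum_i\int_{\bar P(F_S)}\kappa_i(p)\Phi_i(gp)\,dp ,
\]
where the $\kappa_i$ are test functions and the $\Phi_i$ satisfy the same hypotheses at $v_0$ and outside $S$ as $\Phi$. Here $dp$ is the invariant measure of $N\backslash G$ on the open subset $\bar P$.

The map $p\mapsto p^{-1}w$ identifies $\bar P$ with an open set of the manifold of Lagrangian bases, which is locally closed in $W^2$. Choose a Schwartz function $\eta$ on $T^2(F_S)$ with $\eta(y_1^*,y_2^*)=1$. We can find $\varphi_i\in\mathcal S_S$ that vanishes at the Lagrangian bases outside this open set and satisfies
\[
\omega(p)\varphi_i(w;\cdot)=\overline{\kappa_i(p)}\,\eta,\qquad p\in\bar P(F_S).
\]
Set $\mathcal X=\bigoplus_i\mathcal S_S\otimes\Phi_i$ and $x=\sum_i\varphi_i\otimes\Phi_i$.

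The Levi subgroup of $P_2$ moves $w$ by elements of $M$. Hence \eqref{unfold} gives, for $h\in P_2(F_S)$ and any Schwartz function $\varphi^S$ outside $S$,
\begin{equation}\label{collapse}
\theta(x\otimes\varphi^S)_{y_1,y_2}(h)=c(h)\int_{N(\A^S)\backslash G(\A^S)}\overline{\Phi_T(m_hg)}\;\omega(g)\varphi^S(w;y_1,y_2)\,dg .
\end{equation}
Here $m_h\in M(F_S)$ and $c(h)$ is a scalar, with $m_1=1$ and $c(1)=\eta(y_1,y_2)$. The same formula holds for $V^*$, with $B$ in place of $T$.

At almost all primes, the standard Schwartz function makes $g\mapsto\omega(g)\varphi(w;y_1^*,y_2^*)$ supported on $N(F_\p)G(\O_\p)$. At the remaining primes we can concentrate this function near $p^S$, as above. Thus there is a $\varphi^{*S}$ for which the starred version of \eqref{collapse} is nonzero at $h=1$. By \eqref{exchange}, the coefficient $\theta^*(x\otimes\varphi^{*S})^\flat$ is nonzero somewhere on $P_2^*(\A)$. We absorb into $\varphi^{*S}$ the component of this point outside $S$.

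From now on, write $\theta^*(x')=\theta^*(x'\otimes\varphi^{*S})$ for $x'\in\mathcal X$. Write $\theta(x')$ for the lift to $O(V)$ with the standard function outside $S$. The two characters $\chi^\flat$ are conjugate under the diagonal torus over $F_S$. We have therefore obtained a continuous functional $\lambda$ on $\mathcal X$ and an element $h_0\in P_2(F_S)$ such that
\begin{equation}\label{lambda}
\lambda\text{ transforms by }\chi^\flat,\qquad\lambda(\ker\theta^*)=0,\qquad\lambda(h_0x)\neq0 .
\end{equation}

\emph{Step 2. We claim that $\ker\theta\subset\ker\theta^*$.}
Decompose the $\Phi_i$ into components in irreducible cuspidal representations $\pi$. Each $\pi$ is unramified outside $S$ and has $\pi_{v_0}\cong\rho$. Since $\rho$ is generic, the Arthur parameter of $\pi$ is generic \cite{HLL}. By \cite[Theorem 1.5.2]{Ar}, $\pi$ has multiplicity one, and it transfers to an isobaric sum of unitary cuspidal representations on $GL_5$. By \cite{JS}, no quadratic twist of its standard $L$-function vanishes at $s=1$.

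The parameter of $\rho$ does not contain the trivial character. Hence $\rho$ does not occur in the theta correspondence with the split group $O(4)$ \cite[Theorem 4.1]{AG}. Both $T\oplus\HH$ and $B\oplus\HH$ are split at $v_0$, so the lifts of $\pi$ to these spaces, and to the smaller ones in their towers, vanish. By the tower property \cite{Ral}, the lifts to $O(V)$ and $O(V^*)$ are cuspidal.

By Howe duality \cite{Ho2,GT2}, each of these lifts is either zero or irreducible, and in the second case the lifting map is the tensor product of the local maps onto the irreducible local lifts. Distinct $\pi$ have orthogonal lifts. The decomposition of the $\Phi_i$ converges in the space of rapidly decreasing forms, so it commutes with $\theta$ and $\theta^*$. It is therefore enough to prove the claim for one $\pi$, and we may assume that its lift to $O(V^*)$ is not zero.

The local lifts of $\pi_v$ are then nonzero for $v\in S$. At a prime $\p$, the local lift to $O(V)$ is nonzero, and so is the image of the product of the two spherical vectors \cite[Ch.~5]{MVW}. We now use \cite[Theorems 1.3 and 1.4]{GQT}, in the case $m=d(n)+1$ of that paper. For our dual pair it says the following. If the lower lifts vanish, all the local lifts are nonzero, and the standard $L$-function twisted by the discriminant character does not vanish at $s=1$, then the global lift is nonzero. Thus $\theta$ is not zero on $\pi$, and its kernel is that of the local map at $S$. Since $\theta^*$ factors through the same local map, the claim follows.

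\emph{Step 3.}
By Step 2 and \eqref{lambda}, $\lambda$ descends to $\mathcal F=\mathcal X/\ker\theta$, which is a space of spherical cusp forms on $O(V)$. Apply Lemma \ref{orth2} to $\theta(h_0x)$. Together with \eqref{exchange}, it shows that $\theta(x)_{y_1,y_2}$ is nonzero on $P_2(\A)$. By \eqref{collapse}, $\Phi_T$ is nonzero on $P(F_S)G(\A^S)$. Hence $T$ occurs in $\Phi$.
\end{proof}

\section{The case of even degree}\label{even}

Let $n\geq4$ be even, and write again $T=T_0\oplus T'$. Let $\pi$ and $\Sigma$ be as in Theorem \ref{main}. Choose a finite place $v_0\notin\Sigma$, of odd residual characteristic, at which $-1,t_1,\dots,t_n$ are squares and $\pi_{v_0}$ is unramified and generic. Both $T_0$ and $T'$ are split at $v_0$.

Let $U$ be the unipotent radical of the parabolic subgroup with Levi factor $GL_{n-2}\times Sp_4$. It maps onto $U_{T_0}$, and so it acts on the Weil representation $\omega$ of index $T_0$ at $v_0$. Consider the following smooth representation of $Sp_4(F_{v_0})$:
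\[
E=(\pi_{v_0}\otimes\bar\omega)_{U(F_{v_0})} .
\]

\begin{lemma}\label{local}
Some $\rho$ as in Section \ref{theta} is a subquotient of $E$.
\end{lemma}

\begin{proof}
All groups in this proof are taken over $F_{v_0}$, with residue field of order $q$. Since $\pi_{v_0}$ is generic, no root of the dual group takes the value $q$ on its Satake parameter \cite{Re}. The only possible reducibility of its principal series then comes from the subgroup $SL_2$ \cite[\S7]{Ta}. Hence $\pi_{v_0}$ is fully induced from a representation $\tau\otimes\sigma$ of $GL_{n-2}\times Sp_4$, with $\sigma$ generic.

The functions supported on the open cell form the subspace $C_c^\infty(U)\otimes\tau\otimes\sigma$. Coinvariants under $U$ are exact, so $E$ contains $\sigma\otimes\bar\omega$. Since $T_0$ is split, the restriction of $\bar\omega$ to $Sp_4$ is the space of Schwartz functions on $W^{(n-2)/2}$. This has $\ind_{J_1}^{Sp_4}1$ as a subquotient, where $J_1$ is the stabilizer of a nonzero vector of $W$. Thus $\ind_{J_1}^{Sp_4}(\sigma|_{J_1})$ is a subquotient of $E$.

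The quotient of $J_1$ by the center of its Heisenberg group is $SL_2\ltimes F_{v_0}^2$. The nontrivial characters of $F_{v_0}^2$ form one orbit, and their stabilizer is the image of a maximal unipotent subgroup $N_\circ$ of $Sp_4$. Since $\sigma$ is generic, it follows that $\sigma|_{J_1}$ has $\ind_{N_\circ}^{J_1}\chi_\circ$ as a subquotient, for a generic character $\chi_\circ$. Hence the Gelfand--Graev representation $\ind_{N_\circ}^{Sp_4}\chi_\circ$ is a subquotient of $E$. It maps onto the $\chi_\circ$-generic member of our supercuspidal packet.
\end{proof}

Since $\rho$ is supercuspidal, its isotypic part $E_\rho$ is a nonzero direct summand of $E$. A generic representation has split Bessel functionals. This is proved for $GSp_4$ in \cite{RS}, and it passes to $Sp_4$ because all the multiples of a split form are equivalent. Therefore $E_\rho$ has a nonzero twisted Jacquet module for $T'$.

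The twisted Jacquet module of $E$ for $T'$ is that of $\pi_{v_0}$ for $T$. The isomorphism is the local version of \eqref{FJcoef}, and it is induced by
\[
\iota(\xi\otimes\bar\varphi)=\int\pi_{v_0}(\alpha)\xi\;\overline{\varphi(\alpha)}\,d\alpha .
\]
Indeed, on the group generated by $N$ and the elements $\alpha$, the representation $\omega$ is compactly induced from the character $\chi_{T_0\oplus0}$ of $N$. We can therefore choose $\zeta\in\pi_{v_0}\otimes\bar\omega$ whose image in $E$ lies in $E_\rho$, and such that $\xi_{v_0}=\iota(\zeta)$ is detected by some element of $Wh_T(\pi_{v_0})$.

\begin{proof}[Proof (of Theorem \ref{main} for even $n$)]
Choose an adapted $S\supset\Sigma\cup\{v_0\}$, with $v_1\neq v_0$, outside of which $\pi$ is unramified. Set $S_0=S\setminus\{v_0\}$. As in the odd case, extend $\xi$ to a vector $\xi_{S_0}$ on which an element of $Wh_T(\pi_{S_0})$ is not zero. Apply Lemma \ref{spread} separately at $S_0$ and at $v_0$. The form $\xi_{S_0}^\natural\otimes\xi_{v_0}^\natural\otimes\xi^0$ is nonzero, spherical and pure.

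Proposition \ref{reduce} gives a matrix $B=T_0\oplus B'$, with $B'\sim_ST'$, whose coefficient is nonzero on $P(F_S)$. By Lemma \ref{spread} at $v_0$, there are a $P(F_{S_0})$-translate $\xi_1$ of $\xi_{S_0}^\natural$ and an element $a\in GL_n(F_{v_0})$, with $B[a]=T$, such that
\begin{equation}\label{nonzero}
(\xi_1\otimes\xi_{v_0}\otimes\xi^0)_B(m(a))\neq0 .
\end{equation}

We will now make $a$ block diagonal. Write $a=h\,(1\oplus a')$, with $B'[a']=T'$ and $h\in O(B)(F_{v_0})$. Since $B'$ is split at $v_0$, we can modify $a'$ by an element of $O(B')$ so that $h$ is a rotation of spinor norm one. The form $B$ is isotropic at $v_1$. By strong approximation, there is $\gamma\in SO(B)(\O)$ arbitrarily close to $h$ at $v_0$. The $B$-th coefficient is left invariant under $m(\gamma)$. Multiplying by $m(\gamma)^{-1}$ has no effect outside $S$, and at $S_0$ it replaces $\xi_1$ by another translate. We may therefore assume that $a=1\oplus a'$ in \eqref{nonzero}.

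Let $\Phi$ be the form on $Sp_4$ given by \eqref{FJ} with index $T_0$ and the following data: $\xi_1\otimes\bar\varphi_{S_0}$ at $S_0$, the tensor $\zeta$ at $v_0$, and the spherical data outside $S$. Then $\Phi$ is a spherical bounded form. It depends on $\zeta$ only through its image in $E$, so it generates a multiple of $\rho$ at $v_0$. If $\varphi_{S_0}$ is close to a delta function, \eqref{FJcoef} and \eqref{nonzero} show that $\Phi_{B'}(m(a'))\neq0$.

By Proposition \ref{two}, $T'$ occurs in $\Phi$. By \eqref{FJcoef}, $T$ occurs in $\xi_1\otimes\xi''\otimes\xi^0$ for some $\xi''\in\pi_{v_0}$, and hence in $\xi_{S_0}^\natural\otimes\xi''\otimes\xi^0$. Fact (b), with $R=S_0$, gives the conclusion.
\end{proof}

Observe that the hypothesis of genericity was used only in Lemma \ref{local}, at the single place $v_0$.

\section{Applications: Bessel periods}

\begin{proof}[Proof (of Corollary \ref{hasse})]
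A nonzero global coefficient restricts to a nonzero Bessel functional at every place. The converse is Theorem \ref{main} with $\Sigma$ empty.
\end{proof}

\begin{proof}[Proof (of Corollary \ref{periods})]
Let $\xi_1,\dots,\xi_r\in\pi_\Sigma$ and $\zeta_1,\dots,\zeta_r\in\tau$, and set $I(\Lambda)=\sum_i\langle\Lambda(\xi_i),\zeta_i\rangle$ for $\Lambda\in Wh_{T,\tau}(\pi_\Sigma)$. To prove density, we must show that if $I$ is not identically zero, then it is nonzero on some period. Fix $\zeta_0\neq0$ in $\tau$, and define
\[
\xi=\sum_i\int_{M_T(F_\Sigma)}\langle\zeta_0,\tau(h)\zeta_i\rangle\,\pi(h)\xi_i\,dh .
\]
By the Schur orthogonality relations, $\Lambda(\xi)=c\,I(\Lambda)\zeta_0$ for every $\Lambda$, with $c\neq0$. Hence some element of $Wh_T(\pi_\Sigma)$ is nonzero on $\xi$.

By Theorem \ref{main}, there is $\xi'$ such that $(\xi\otimes\xi')_T$ is a nonzero function on the compact space $[M_T]$. By construction, this function lies in the $\tau$-isotypic part of $L^2([M_T])$. It is therefore not orthogonal to some irreducible subrepresentation $\tau\otimes\tau'$. This gives a period $\Lambda$ with $\Lambda(\xi)\neq0$, that is, with $I(\Lambda)\neq0$.

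Finally, let $v$ be a real place at which $T$ is definite. The representation $\pi_v$ is a quotient of one induced from an admissible representation $\sigma$ of the Siegel Levi subgroup. By \cite{GW}, the Bessel functionals of the induced representation form an $M_T(F_v)$-module isomorphic to $\sigma'$. Since $M_T(F_v)$ is maximal compact in the Levi subgroup, $Wh_{T,\tau_v}(\pi_v)$ is finite dimensional. If $\Sigma$ consists of such places, $Wh_{T,\tau}(\pi_\Sigma)$ is finite dimensional as well, and a dense subspace is the whole space.
\end{proof}

\end{document}
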